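# Finite-time blow-up for the three-dimensional Navier–Stokes–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, compactly supported data on $\mathbb R^3$ for which the solution of the incompressible Navier–Stokes–Maxwell system with Ohm's law becomes singular in finite time. There is no external force and no boundary. The viscosity, the conductivity and the speed of light are arbitrary. The result holds with dissipation $(-\Delta)^\alpha$ for every $1\le\alpha<3/2$, and the upper limit is sharp. The velocity stays bounded in every $L^p$ with $2\le p<\infty$. The singularity is caused by a cascade of thin electromagnetic sheets, each of which steers the fluid so as to amplify the next.

## 1. Introduction

We study the Cauchy problem on $\mathbb R^3$ for

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nu(-\Delta)^\alpha u+\nabla\pi=j\times B, &&\operatorname{div}u=0,\\
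&\tfrac1c\partial_tE-\nabla\times B=-j, && j=\sigma(cE+u\times B),\\
&\tfrac1c\partial_tB+\nabla\times E=0, &&\operatorname{div}B=0 .
\end{aligned}\tag{1.1}
$$

The case $\alpha=1$ is the Navier–Stokes–Maxwell system, and $\nu=0$ is the Euler–Maxwell system. The basic question for these models is whether large smooth solutions remain smooth.

### 1.1. Previous results

For the planar Euler–Maxwell system with a divergence-free (solenoidal) Ohm law and a magnetic field normal to the plane, Arsénio and Houamed [4] proved global well-posedness when $c$ is large compared with the data. Houamed [8] lowered the regularity needed for local well-posedness under the sub-luminal condition $\|u_0\|_\infty<c$. He also showed that, with the Ohm law in (1.1), electric charge causes norm inflation. His inflating solutions are global and smooth.

For $\nu>0$ and $\alpha=1$, Masmoudi [13] proved global regularity in two dimensions. In three dimensions the following are known.

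- Small data in $\dot H^{1/2}$ give global solutions [7, 9].
- A class of axisymmetric data gives global solutions when $c$ is large [3].
- Global weak solutions exist when the electromagnetic field is small in $\dot H^s$, $\frac12\le s<\frac32$ [2].
- For $\alpha=3/2$, all smooth data give global smooth solutions. This is due to Kang, Lee and Nguyen [10, Theorem 1.2], who call this exponent "possibly critical".

In 2026, blow-up was announced for the Navier–Stokes equations with a smooth external force [14, 11], and for the unforced Euler equations (see [16]). Taking $E=B=0$ transfers these results to the forced and inviscid versions of (1.1). To our knowledge, no singularity from smooth finite-energy data was known for (1.1) itself with $\nu>0$ and $\alpha\ge1$.

### 1.2. The result

**Theorem.** *Let $1\le\alpha<3/2$ and $\nu,\sigma,c,\epsilon>0$. There are divergence-free fields $u_0,E_0,B_0\in C_c^\infty(\mathbb R^3)$ with*

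$$\|u_0\|_{L^\infty}\le(1+\epsilon)c,\qquad \|(E_0,B_0)\|_{L^2}\le\epsilon,$$

*for which the smooth solution of (1.1) has a finite maximal existence time $T^*$. Moreover:*

**(a)** $\displaystyle\int_0^{T^*}\|u(t)\|_{L^\infty}\,dt=\infty$.

**(b)** *There is a point $x_*$ such that, for every $\eta>0$ and all $t<T^*$,*

$$|u(t,x)|\le C_\eta\big(1+|x-x_*-cte_3|^{-\eta}\big).$$

*In particular, $\sup_{t<T^*}\|u(t)\|_{L^p}<\infty$ for $2\le p<\infty$.*

Thus global regularity fails for the three-dimensional Navier–Stokes–Maxwell system. Together with [10], the theorem shows that $3/2$ is the critical dissipation exponent. It covers the range $5/4\le\alpha<3/2$, in which the fluid equation alone is globally regular [12]. Part (b) shows that the Prodi–Serrin criteria with finite spatial exponent fail for (1.1).

The proof exploits the two features singled out in [8]: the speed of light as a threshold, and a current that is not divergence-free. It says nothing about the solenoidal Ohm law, about sub-luminal data, or about the case $E=B=0$. Super-luminal velocities are admissible in the Cauchy problem, although they lie outside the physical range of the model.

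### 1.3. The mechanism

Take $c=\sigma=1$ and move at the speed of light in the direction $e_3$. Let $w=u-e_3$. A thin electromagnetic sheet with electric field $a\perp e_3$ is at rest in this frame. Its energy grows at the rate $w_3$, which we call the *gain*. It exerts on the fluid the drag $-(w\cdot a)a-w_3|a|^2e_3$.

This drag is anisotropic, so the sheet acts like a set of vanes. We use two annular patterns. An *amplifier* increases $w_1$ at its centre. A *converter* turns part of $w_1$ into gain at a point ahead of the sheet. Sheet $n$ consists of $n^4$ concentric amplifiers and one converter. Sheet $n+1$ is much smaller and sits where that converter produces the most gain. Since it lies ahead, no radiation from earlier sheets can reach it.

All sheets are present initially, with rapidly decreasing amplitudes. We prove that sheet $n$ cannot reach a prescribed strength before sheet $n+1$ does. In a smooth solution all but finitely many sheets remain weak, so no sheet can be the first to reach its prescribed strength. But the background flow brings the first sheet to that strength in finite time.

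Amplification of waves by a moving conductor goes back to Zel'dovich [17]. For Maxwell's equations with Ohm's law and a *prescribed* velocity, it was used by Yu [15]. Cascades of separated layers were used to construct fluid singularities by Córdoba and Martínez-Zoroa [5]. The nested amplifiers are reminiscent of De Giorgi's unbounded solutions of elliptic systems [6]. Lemma 2.1 uses Alinhac's ghost weight [1], and Section 7 uses the standard first corrector of geometric optics.

## 2. Linear estimates

### 2.1. Setting

The substitution $x'=\sigma cx$, $t'=\sigma c^2t$, $(u,E,B)=c(u',E',B')$ reduces the problem to $c=\sigma=1$, with a new $\nu>0$. From now on $c$ denotes a small positive constant. Put

$$\mu=2\alpha\in[2,3),\qquad \theta=3-\mu\in(0,1].$$

We use the classical local theory. Data in $\bigcap_mH^m$ have a unique maximal solution in $\bigcap_m C^1([0,T^*);H^m)$, and its $L^2$ norm is nonincreasing. If $T^*<\infty$, its $H^2$ norm is unbounded. These facts follow from energy estimates and the tame product estimates in $H^m$, $m\ge2$.

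All functions are written in the variables $t$ and $y=x-te_3=(y',y_3)$, and $\partial_t$ is taken at fixed $y$. Let $w=u-e_3$, $F=(E,B)$ and $\nabla'=(\partial_1,\partial_2,0)$. Maxwell's equations with Ohm's law become

$$\mathcal LF:=\partial_tF+\mathcal A\,\partial_3F+\mathcal DF+\mathcal J(w)F=0,$$

where

$$\mathcal AF=-(E+e_3\times B,\ B-e_3\times E),\qquad \mathcal DF=(-\nabla'\times B,\ \nabla'\times E),$$

$$\mathcal J(w)F=(E+e_3\times B+w\times B,\ 0).$$

The matrix $\mathcal A$ is symmetric. Its kernel consists of the vectors $\iota(a)=(a,e_3\times a)$ with $a\perp e_3$. Let $\Pi$ be the orthogonal projection onto this kernel. The field $\iota(a)$ carries the current $j=(w\cdot a)e_3-w_3a$. Direct calculation gives

$$\Pi\mathcal D\iota(a)=0,\qquad \Pi\mathcal J(w)\iota(a)=-\tfrac12w_3\,\iota(a).\tag{2.1}$$

Its Lorentz force is

$$j\times B=-Q(a)w,\qquad Q(a):=a\otimes a+|a|^2e_3\otimes e_3.\tag{2.2}$$

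We use the following notation:

- $\|g\|_{q,p}$ is the norm of $L^q(\mathbb R_{y_3};L^p(\mathbb R^2_{y'}))$.
- $\Delta_\ell g=g(\cdot+\ell)-g$, for horizontal vectors $\ell$ with $0<|\ell|\le1$.
- $[g]_\kappa$ is the $\kappa$-Hölder seminorm for the parabolic distance $|t-s|^{1/\mu}+|y-\tilde y|$, taken over distances at most $1$.

### 2.2. Only the gain matters

**Lemma 2.1.** *Let $t_1\le T$. Let $u$ be smooth with bounded derivatives on $[0,t_1]\times\mathbb R^3$, with $|u|\le4+|y-P|^{-1/20}$ for some point $P$. Let $F$ be a smooth finite-energy solution of $\mathcal LF=J$, where $F(0)$ and $J$ are supported in $\mathbb H=\{y_3\le Z\}$. Then $F(t)$ is supported in $\mathbb H$, and*

$$\frac{\|F(t)\|_2}{g(t)}\le C_T\Big(\|F(0)\|_2+\int_0^t\frac{\|J(s)\|_2}{g(s)}ds\Big),\qquad g(t)=\exp\Big(\frac12\int_0^t\sup_{\mathbb H}(w_3)_+\,ds\Big).$$

*Proof.* Put $\mathcal E=|F|^2/2$, $\Theta=E\times B$ and $q=\mathcal E-\Theta_3$. Since $|\Theta|\le\mathcal E$, we have $0\le q\le2\mathcal E$ and $|\Theta-\mathcal Ee_3|^2\le2\mathcal Eq$. For a bounded, nondecreasing, absolutely continuous weight $\omega(y_3)\ge0$, Poynting's identity gives

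$$\frac d{dt}\int\omega\mathcal E+\int\omega'q=\int\omega\,(u\cdot\Theta-|E|^2+J\cdot F).$$

Taking $\omega$ to vanish exactly on $\mathbb H$ proves the support statement, by Grönwall's lemma.

Next, let $\varphi'(y_3)=25|y_3-P_3|^{-1/10}\mathbf 1_{|y_3-P_3|\le1}$, with $\varphi(-\infty)=0$. Then $\varphi$ is bounded and $|u|^2\le25+\varphi'$. Hence

$$u\cdot\Theta\le u_3\mathcal E+|u|\sqrt{2\mathcal Eq}\le(w_3+52)\mathcal E+\varphi'q .$$

With $\omega=e^\varphi$, the last term is absorbed on the left. Grönwall's lemma finishes the proof. ∎

### 2.3. Stokes potentials

Let $\Omega(\tau,x)$ be the kernel of $e^{-\nu\tau(-\Delta)^\alpha}\mathbb P$, where $\mathbb P$ is the Leray projector. Write $\lambda=\tau^{1/\mu}$. Scaling and a dyadic decomposition of the symbol give the standard bounds

$$|\partial_\tau^l\nabla^i\Omega(\tau,x)|\le C_{i,l}(\lambda+|x|)^{-3-i-\mu l}.\tag{2.3}$$

By reflection symmetry,

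$$\Omega_{31}=\Omega_{32}=0\quad\text{on }\{x_3=0\}.\tag{2.4}$$

The steady kernel is

$$G(x)=\int_0^\infty\Omega(\tau,x)\,d\tau=c_0|x|^{-\theta}\Big((2-\theta)I+\theta\,\frac{x\otimes x}{|x|^2}\Big),\qquad c_0>0.\tag{2.5}$$

Indeed, homogeneity, rotation covariance and $\operatorname{div}G=0$ determine this form. The trace of $G$ is a positive multiple of a Riesz kernel, which fixes the sign.

In the moving frame, set $H(\tau,y)=\Omega(\tau,y+\tau e_3)$ and

$$\mathcal Sf(t)=\int_0^tH(\tau)*f(t-\tau)\,d\tau .$$

Forces are extended by zero to negative times.

**Lemma 2.2.** *Let $0<\rho\le1$. Let $\omega\ge0$ be supported in $[-\rho^2,\rho^2]$, with $\int\omega=1$. Suppose that*

$$|f(t,y)|\le\rho^{1-\mu}\,\mathbf 1_{|y'-P'|\le2\rho}\ \omega(y_3-P_3).$$

*Then the following hold, with constants independent of the time interval.*

**(a)** $|\mathcal Sf(t,y)|\le C\big(\rho/(\rho+|y-P|)\big)^\theta$.

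**(b)** $[\mathcal Sf]_{3/4}\le C\rho^{-3/4}$.

**(c)** *If $1\le R\le\rho^{-1/2}$ and $\tau_0=(R^{1/2}\rho)^\mu$, then*

$$\mathcal Sf(t,y)=\int_0^{\tau_0}\!\!\int_{\mathbb R^3}\Omega\big(\tau,y-(\eta',P_3)\big)f(t-\tau,\eta)\,d\eta\,d\tau+O(R^{-\theta/2}).$$

*Proof.* We first check that $\int_0^\infty|H(\tau,y)|\,d\tau\le C|y|^{-\theta}$. For $\tau\le|y|/2$, use $|y+\tau e_3|\ge|y|/2$ in (2.3). The range $\tau>|y|/2$ contributes at most $C|y|^{-\theta/\mu}$ if $|y|\le1$. If $|y|>1$, it contributes at most

$$C\int_{\mathbb R}\big(|y|^{1/\mu}+|y_3+\tau|\big)^{-3}d\tau\le C|y|^{-2/\mu}.$$

Both bounds suffice, because $\mu\theta\le2$. Integrating over the support of $f$ proves (a).

By (2.3), $\|\partial_\tau^l\nabla^i\Omega(\tau)\|_{\infty,p'}\le C\lambda^{-1-2/p-i-\mu l}$, where $p'$ is the conjugate exponent. Translate $H$ by a parabolic distance $d\le1$. Use the mean value theorem where $\lambda\ge2d$, and estimate the two terms separately elsewhere. The resulting increment of $\mathcal Sf$ is at most

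$$C\sup_t\|f\|_{1,p}\int\lambda^{-1-2/p}\min(1,d/\lambda)\,\lambda^{\mu-1}d\lambda .\tag{2.6}$$

Choose $2/p=\mu-7/4$. Then $\|f\|_{1,p}\le C\rho^{-3/4}$, and the integral over $(0,\infty)$ equals $Cd^{3/4}$. This proves (b).

For (c), the times $\tau>\tau_0$ contribute at most $C\rho^\theta\int_{\tau_0}^\infty\lambda^{-3}d\tau\le CR^{-\theta/2}$. For $\tau\le\tau_0$, the argument of the kernel has been shifted by at most $\rho^2+\tau_0\le2R\rho^2$. By the calculation in (2.6), this costs $C(R\rho)^{3/4}\le CR^{-3/4}$. ∎

**Lemma 2.3.** *On subintervals of $[0,T]$ starting at $0$, the following hold.*

**(a)** $\|\mathcal Sf\|_\infty+[\mathcal Sf]_{1/3}+\sup_{t,\ell}|\ell|^{-3/4}\|\Delta_\ell\mathcal Sf\|_{\infty,3}\le C_T\sup_t\|f\|_{1,3}$.

**(b)** *For $q\in\{8,\infty\}$, $\ \|\mathcal S\operatorname{div}f\|_\infty+[\mathcal S\operatorname{div}f]_{3/4}\le C_T\sup_t\|f\|_{q,\infty}$. Also,*

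$$\|\mathcal S\operatorname{div}f(t)\|_\infty\le C\int_0^t(t-s)^{-1/\mu}\|f(s)\|_\infty\,ds.$$

**(c)** *At distance at least $d\in(0,1]$ from $\bigcup_t\operatorname{supp}f(t)$, we have $|\nabla_{t,y}\mathcal Sf|\le C_Td^{-6}\sup_t\|f\|_{L^1}$.*

*Proof.* Now $\lambda$ ranges over a bounded interval, so $\lambda^{\mu-1}\le C_T\lambda$. The first two bounds in (a) follow from the proof of (2.6) with $p=3$. The third follows from Young's inequality and $\|\Delta_\ell H\|_{\infty,1}\le C\lambda^{-1}\min(1,|\ell|/\lambda)$.

For (b), repeat the argument with $\|\partial_\tau^l\nabla^{i+1}\Omega\|_{q',1}\le C\lambda^{-1-1/q-i-\mu l}$.

For (c), note that $\lambda+|y+\tau e_3|\ge c_T|y|$. Hence $|H|+|\nabla_{\tau,y}H|\le C_Td^{-6}$ for $|y|\ge d$. ∎

## 3. The initial data

### 3.1. Amplifier and converter

Fix a nonzero radial function $\zeta\in C_c^\infty(\{\eta\in\mathbb R^2:1<|\eta|<2\})$. For a horizontal vector field $b\in C_c^\infty(\mathbb R^2)$, define its response matrix

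$$\mathcal V_b(y)=-\int_{\mathbb R^2}G\big(y-(\eta,0)\big)Q(b(\eta))\,d\eta .$$

It is continuous and tends to zero at infinity.

The **amplifier** is $b_A=\zeta(\eta)(e_1-M_0\eta_1\eta_2e_2)$. By (2.5) and parity,

$$\mathcal V_{b_A}(0)e_1=\gamma_1e_1,\qquad \mathcal V_{b_A}(0)e_3=-\gamma_3e_3,\tag{3.1}$$

where $\gamma_3=c_0(2-\theta)\int|\eta|^{-\theta}|b_A|^2\,d\eta>0$ and

$$\gamma_1=c_0\int|\eta|^{-\theta}\zeta^2\Big(\theta M_0\frac{\eta_1^2\eta_2^2}{|\eta|^2}-(2-\theta)-\theta\frac{\eta_1^2}{|\eta|^2}\Big)d\eta .$$

Since $\theta>0$, we can fix $M_0$ so large that $\gamma_1>0$.

The **converter** is $b_C=\zeta e_1$. By (2.5),

$$\big(\mathcal V_{b_C}(y)e_1\big)_3=c_0\,y_3\,\partial_1\!\int|y-(\eta,0)|^{-\theta}\zeta(\eta)^2\,d\eta .$$

This function is not identically zero, and it has the form $y_3\frac{y_1}{|y'|}\phi(|y'|,|y_3|)$. It therefore attains its maximum over $\mathbb R^3$ at a point $y^*$ with

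$$y_2^*=0,\qquad y_3^*>0,\qquad \beta:=\big(\mathcal V_{b_C}(y^*)e_1\big)_3>0.\tag{3.2}$$

Finally, fix $\chi\in C_c^\infty(-1,1)$ with $\int\chi=0$ and $\int\chi^2=1$.

### 3.2. Parameters

The constants $C$, $c$ and those in $O(\cdot)$ depend only on $\alpha$, $\nu$ and the profiles just fixed. We choose, in this order:

1. a small $\delta\in(0,1/10)$, with $10\delta\le\epsilon$;
2. a large $D\ge4$, depending only on the constants $C$;
3. a large integer $n_0\ge1/\delta$;
4. the background flow of §3.3;
5. a large number $L$.

Constants $C_*$ may depend on $\delta$, $n_0$ and the background flow, but not on $L$ or $D$. We take $L$ so large that $C_*\le e^L$. The symbol $o(1)$ refers to $L\to\infty$.

For $n\ge n_0$, put

$$A_n=n^{11},\quad L_n=L+n^{10},\quad R_n=e^{n^5},\quad \varepsilon_n=e^{-n^4},\quad U_n=e^{n^3},\quad h_n=e^{-DL_n}.$$

Let $T=A_{n_0}/\delta\le n_0^{12}$. For any fixed $C,c>0$, a large $n_0$ ensures that

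$$n^CU_n^CR_n^{-c}\le\varepsilon_n,\qquad n^CU_n^C\varepsilon_n\le1.$$

We use these two inequalities without comment.

The annuli are indexed by pairs $k=(n,i)$ with $0\le i\le N=N_n:=n^4$, in lexicographic order. The successor of $k$ is written $k+1$. Set

$$\rho_k=e^{-L_n}R_n^{-i},\qquad (b_k,\kappa_k)=\begin{cases}(b_A,\ n^{-3}),&i<N,\\ (b_C,\ n^{-2}),&i=N.\end{cases}$$

The smallest radius in sheet $n$ is $r_n=\rho_{n,N}\ge e^{-2L_n}$. Each radius in sheet $n$ is at most $R_n^{-1}$ times the preceding radius. Also $h_n\le\rho_k^2$ and $\rho_k\le R_n^{-2}$.

The centres are $P_{n_0}=0$ and $P_{n+1}=P_n+r_ny^*$. They converge to a point $P_\infty$, and $|P_n-P_\infty|\le Cr_n$. Write $P_n=(P_n',Z_n)$, and set

$$\mathbb A_k=\{\rho_k\le|y'-P_n'|\le2\rho_k\},\qquad \mathbb H_n=\{y_3\le Z_n+h_n\}.$$

For $n'>n$, the slab $|y_3-Z_{n'}|\le h_{n'}$ is at distance at least $cr_n$ from $\mathbb H_n$.

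### 3.3. The velocity

Let $V_0=(8\delta,0,1+2\delta)$. Choose the unit vector $x_0\perp e_2$ with $-e_2\times x_0=V_0/|V_0|$. Choose $\psi\in C_c^\infty(0,\infty)$ with $0\le r\psi(r)\le\psi(1)=|V_0|$. Then

$$V(x)=\psi(|x-x_0|)\,e_2\times(x-x_0)$$

is divergence-free, with $V(0)=V_0$ and $|V|\le1+10\delta$. Put $u_0(x)=V(x/\Lambda)$.

Let $\bar u$ solve the fluid equation with datum $u_0$ and no Lorentz force. In the variables $(t/\Lambda,x/\Lambda)$, it solves the same equation with datum $V$ and viscosity $\nu\Lambda^{1-\mu}$. The usual $H^m$ estimates do not depend on the viscosity. So the rescaled solution exists and is Lipschitz on a fixed time interval, uniformly in $\Lambda\ge1$. Fix $\Lambda$ so large that $\bar u$ is smooth on $[0,T]$ and

$$|\bar u|\le3\ \text{ everywhere},\qquad |\bar u-V_0|\le\delta/2\ \text{ at }y=0.\tag{3.3}$$

### 3.4. The electromagnetic field

Let $\chi_n(y_3)=h_n^{-1/2}\chi((y_3-Z_n)/h_n)$ and $\xi_n=\int_{-\infty}^{y_3}\chi_n$. Both are supported in $|y_3-Z_n|\le h_n$, with $\|\chi_n\|_2=1$ and $\|\xi_n\|_2\le Ch_n$. For $k=(n,i)$, define

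$$K_k^0=\kappa_k\exp(-A_n+\gamma_3n^{-3}i),\qquad a_n^0(y')=\sum_{i=0}^{N}\big(K_k^0\rho_k^{1-\mu}\big)^{1/2}\,b_k\Big(\frac{y'-P_n'}{\rho_k}\Big).$$

The electromagnetic datum is

$$(E_0,B_0)=\sum_{n\ge n_0}F_0^n,\qquad F_0^n=\Big(-\nabla\times(\xi_n\,e_3\times a_n^0),\ \ \nabla\times(\xi_na_n^0)\Big).$$

Both fields are divergence-free. The derivatives of $a_n^0$ of order at most two are bounded by $e^{CL_n-A_n/2}$. The difference $F_0^n-\chi_n\iota(a_n^0)$ is $\xi_n$ times a linear combination of first derivatives of $a_n^0$.

For each $m$, we have $\|F_0^n\|_{C^m}\le\exp(C_mDL_n-A_n/2)$. This is summable, because $A_n/L_n\to\infty$. Hence $(E_0,B_0)\in C_c^\infty$. Since $\|a_n^0\|_2^2\le C\sum_i\rho_{n,i}^\theta$ and $D$ is large, $\|(E_0,B_0)\|_2=o(1)$.

The data are invariant under the reflection $y_2\mapsto-y_2$, with $u,E$ transforming as vectors and $B$ as a pseudovector. By uniqueness, so is the solution.

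## 4. Decomposition and bootstrap

Let $(u,F)$ be the maximal smooth solution. We work on $\mathcal I=[0,T]\cap[0,T^*)$.

Let $F^n$ solve $\mathcal LF^n=0$ with datum $F_0^n$, where $\mathcal L$ contains the true velocity. By linearity, $F=\sum_n F^n$. By finite propagation speed, $F^n$ is supported in $\mathbb H_n$. Define

$$a_n(t,y')=a_n^0(y')\exp\Big(\frac12\int_0^tw_3(s,y',Z_n)\,ds\Big),\qquad \Phi^n=\chi_n\iota(a_n),\qquad \Psi^n=F^n-\Phi^n.$$

By (2.2), the Lorentz force of $\Phi^n$ is $\sum_if_{n,i}$, where

$$f_k=-\rho_k^{1-\mu}m_k\,\chi_n^2\,Q\Big(b_k\Big(\frac{y'-P_n'}{\rho_k}\Big)\Big)w,\qquad m_k(t,y')=K_k^0\exp\int_0^tw_3(s,y',Z_n)\,ds .$$

Set

$$v_k=\mathcal Sf_k,\qquad v=\sum_kv_k,\qquad z=u-\bar u-v,\qquad f^e=j\times B-\sum_kf_k .$$

Duhamel's formula gives

$$z=z^e-\mathcal S\operatorname{div}(u\otimes u-\bar u\otimes\bar u),\qquad z^e:=\mathcal Sf^e.\tag{4.1}$$

The ambient flow seen by annulus $k=(n,i)$ is

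$$w^{k}=\bar u-e_3+z+\sum_{l<k}v_l,\qquad W_k(t)=w^{k}(t,P_n)=(X_k,0,Y_k).$$

The middle component vanishes by the reflection symmetry. Finally, put

$$K_k(t)=K_k^0\exp\int_0^tY_k\,ds,\qquad S_n(t)=\int_0^tY_{n,0}\,ds-A_n .$$

We call $K_k$ the *strength* of annulus $k$.

**Proposition 4.1.** *Throughout $\mathcal I$, for all $n$ and $k$:*

- **(B1)** $S_n\le0$;
- **(B2)** $|w|\le U_n$ *on* $\mathbb H_n$;
- **(B3)** $m_k\le4\kappa_k$ *on* $\mathbb A_k$;
- **(B4)** $\|\Psi^n\|_{2,6}\le e^{-4L_n}$;
- **(B5)** $\|z\|_\infty\le\delta/2$.

*In fact $S_n<-1$ for all $n$.*

We first explain why a continuity argument applies to these infinitely many conditions. On a compact subinterval of $\mathcal I$, the velocity has bounded derivatives. With a constant $C'$ depending on that subinterval,

$$m_k\le C'e^{Cn-A_n},\qquad \|F^n\|_{H^2}+\|\Phi^n\|_{H^2}\le C'e^{CDL_n-A_n/2}.$$

So the series above converge absolutely and uniformly, and the $W_k$ are uniformly bounded. It follows that all but finitely many of the conditions hold strictly on that subinterval. All of them hold strictly at $t=0$, and the quantities involved are continuous in time.

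It therefore suffices to **assume (B1)–(B5) on $[0,t_1]\subset\mathcal I$ and prove that they hold strictly there**. This assumption is in force through Section 7.

### 4.1. The large-scale flow

Lemma 2.2, (B2) and (B3) give, for $k=(n,i)$,

$$|v_k|\le CU_n\Big(\frac{\rho_k}{\rho_k+|y-P_n|}\Big)^\theta,\qquad [v_k]_{3/4}\le CU_n\rho_k^{-3/4}.\tag{4.2}$$

We have $|y-P_\infty|\le C(\rho_k+|y-P_n|)$. Hence, for $0<\eta\le\theta$,

$$|v|\le C\Big(\sum_kU_n\rho_k^\eta\Big)|y-P_\infty|^{-\eta}.\tag{4.3}$$

The sum is finite, and it is $o(1)$ for each fixed $\eta$. In particular, $|v|\le o(1)(1+|y-P_\infty|^{-1/20})$. Thus Lemma 2.1 applies to $u$.

The fields $\Phi^n$ have disjoint supports, and $\Phi^{n'}$ vanishes on $\mathbb H_n$ when $n'>n$. Expanding the quadratic expression $j\times B$ therefore gives

$$|f^e|\le C\sum_nU_n|\Psi^n|\sum_{n'\le n}\big(|\Phi^{n'}|+|\Psi^{n'}|\big).$$

By (B3), $\|\Phi^n\|_{2,6}\le Cr_n^{-1}\le Ce^{2L_n}$. With (B4), we obtain

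$$\sup_t\|f^e\|_{1,3}\le C\sum_nnU_ne^{-2L_n}=o(1).$$

Moreover,

$$|u\otimes u-\bar u\otimes\bar u|\le C|z|+o(1)\big(1+|y_3-P_{\infty,3}|^{-1/10}\big),$$

and the function in parentheses belongs to $L^\infty(dy_3)+L^8(dy_3)$. By (4.1) and Lemma 2.3,

$$\|z(t)\|_\infty\le o(1)+C\int_0^t(t-s)^{-1/\mu}\|z(s)\|_\infty\,ds.$$

The singular Grönwall lemma gives $\|z\|_\infty=o(1)$. **This improves (B5).** Lemma 2.3 also gives

$$[\bar u+z-z^e]_{3/4}\le C_*,\qquad [z^e]_{1/3}\le1,\qquad \|\Delta_\ell z^e\|_{\infty,3}\le|\ell|^{3/4}.\tag{4.4}$$

### 4.2. Separation of scales

Let $v_{>n}$ be the sum of the $v_l$ over all sheets after sheet $n$. Those sheets lie at distance at least $cr_n$ from $\mathbb H_n$, and $\sum_l\sup_t\|f_l\|_{L^1}\le1$. By (4.2) and Lemma 2.3(c),

$$|v_{>n}|\le\varepsilon_n,\qquad |\nabla_{t,y}v_{>n}|\le e^{CL_n}\qquad\text{on }\mathbb H_n.\tag{4.5}$$

The smaller annuli within sheet $n$ are handled by (4.2). We conclude that

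$$w=w^k+v_k+O(\varepsilon_n)\qquad\text{for }y'\in\mathbb A_k,\ |y_3-Z_n|\le h_n.\tag{4.6}$$

Let $d_k=R_n^{1/2}\rho_k$. If $|y-P_n|\le d_k$ and $|s-t|\le d_k^\mu$, then (4.2) and (4.4) give

$$|w^k(s,y)-W_k(t)|\le C_*d_k^{1/3}+CU_nR_n^{-3/8}\le\varepsilon_n.\tag{4.7}$$

## 5. The response of one annulus

**Lemma 5.1.** *Let $k=(n,i)$, and suppose that $U_n^{-1}\le Y_k\le X_k\le U_n$ on $[0,t_1]$. Then*

$$m_k=K_k\,(1+O(\kappa_k))\quad\text{on }\mathbb A_k,\tag{5.1}$$

$$v_k(t,y)=K_k\,\mathcal V_{b_k}\Big(\frac{y-P_n}{\rho_k}\Big)W_k+O(\kappa_kK_kX_k+\varepsilon_n)\quad\text{on }\mathbb R^3.\tag{5.2}$$

*On the plane $y_3=Z_n$, the third component of the error in (5.2) is $O(\kappa_kK_kY_k+\varepsilon_n)$.*

*Proof.* We drop the index $k$. Let $M(t)=\max_{\mathbb A}m(t,\cdot)\le4\kappa$, and let $\tau_0=d_k^\mu\le R_n^{-1}$.

By (B2), $m$ changes by $O(U_n\tau_0)$ during a time $\tau_0$. By (4.2), $v$ changes by $O(\varepsilon_n)$ across the slab. Thus Lemma 2.2(c), (4.6) and (4.7) give

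$$
\begin{aligned}
v(t,y)=-\rho^{1-\mu}\int_0^{\tau_0}\!\!\int_{\mathbb A}&\Omega\big(\tau,y-(\eta,Z_n)\big)\,m(t,\eta)\,Q\Big(b\Big(\frac{\eta-P_n'}{\rho}\Big)\Big)\\
&\big[W(t)+v(t-\tau,\eta,Z_n)\big]\,d\eta\,d\tau+O(\varepsilon_n).
\end{aligned}\tag{5.3}
$$

For $t<\tau_0$, this holds because $M\le e^{Cn-A_n}$ on $[0,t]$, so that both sides are $O(\varepsilon_n)$.

By (2.3), $\rho^{1-\mu}\int_0^\infty\!\int_{\mathbb A}|\Omega|\le C$. Hence $\mathcal N(t)=\|v(t)\|_\infty$ satisfies

$$\mathcal N(t)\le C_1M(t)\Big(X(t)+\sup_{[t-\tau_0,t]}\mathcal N\Big)+C\varepsilon_n.\tag{5.4}$$

The product $MX$ changes by $O(\varepsilon_n)$ during a time $\tau_0$, and $C_1M\le1/2$. Put $\mathcal N_0=\sup_t(\mathcal N-2C_1MX)_+$. Then (5.4) yields $\mathcal N_0\le\mathcal N_0/2+C\varepsilon_n$. Therefore

$$\|v(t)\|_\infty\le C(MX+\varepsilon_n).\tag{5.5}$$

Now take $y_3=Z_n$. By (2.4) and the block form of $Q$, the third component of the integral in (5.3) involves only $Y+v_3$. So (5.4) holds with $Y$ in place of $X$ and with $\sup_\eta|v_3(t,\eta,Z_n)|$ in place of $\mathcal N$. The same argument gives

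$$|v_3(t,\cdot,Z_n)|\le C(MY+\varepsilon_n).\tag{5.6}$$

By (4.6), (4.7) and (5.6),

$$w_3=Y+O(MY+\varepsilon_n)\ge Y/2\qquad\text{on }\mathbb A\times\{Z_n\}.$$

Thus $M'\ge YM/2$ almost everywhere, and $\int_0^tMY\le2M(t)\le8\kappa$. Consequently,

$$\log\frac mK=\int_0^t(w_3-Y)\,ds=O(\kappa+T\varepsilon_n)=O(\kappa).$$

This is (5.1).

Finally, insert (5.1) and (5.5) into (5.3). In the term containing $W$, extend the $\tau$-integral to infinity, at a cost $O(U_nR_n^{-\theta/2})$. This gives (5.2). Using (5.6) instead of (5.5) gives the last assertion. ∎

## 6. The cascade

### 6.1. The recursion

Suppose that the hypothesis of Lemma 5.1 holds for $k=(n,i)$. Then $K_k\le5\kappa_k$, by (5.1) and (B3).

If $i<N$, then $W_{k+1}=W_k+v_k(t,P_n)$. By (3.1),

$$
\begin{aligned}
X_{k+1}&=X_k\big[1+(\gamma_1+O(n^{-3}))K_k\big]+O(\varepsilon_n),\\
Y_{k+1}&=Y_k\big[1-(\gamma_3+O(n^{-3}))K_k\big]+O(\varepsilon_n).
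\end{aligned}\tag{6.1}
$$

If $i=N$, then $W_{k+1}=W_k+v_k(t,P_{n+1})+O(\varepsilon_n)$ by (4.7). By (3.2),

$$
\begin{aligned}
X_{k+1}&=X_k\big[1+O(n^{-2})\big],\\
Y_{k+1}&=Y_k\big[1+O(K_k)\big]+(\beta+O(n^{-2}))K_kX_k+O(\varepsilon_n).
\end{aligned}\tag{6.2}
$$

Since $Y_k\ge U_n^{-1}$, every error $O(\varepsilon_n)$ here is at most $n^{-20}Y_k$.

We claim that, for all $k=(n,i)$,

$$e^{-Cn^2}\le Y_k\le X_k\le e^{Cn^2}.\tag{6.3}$$

For the first annulus, (3.3) and (B5) give

$$7\delta\le X_{n_0,0}\le9\delta,\qquad \delta\le Y_{n_0,0}\le3\delta.\tag{6.4}$$

As long as Lemma 5.1 applies, (6.1) and (6.2) have three consequences for each sheet $n$. The ratio $Y/X$ increases by at most $Cn^{-2}$. The quantity $\log X$ increases by at most $Cn$. The quantity $\log Y$ decreases by at most $Cn$. For large $n_0$, the ratio therefore stays below $1$, and (6.3) holds at the next step. Since $e^{Cn^2}\le U_n$, Lemma 5.1 applies again. This proves (6.3) by induction.

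By (4.5), (5.5) and (6.3), $|w|\le Cn^5e^{Cn^2}<U_n$ on $\mathbb H_n$. **This improves (B2).**

### 6.2. The annuli of a sheet reach their strengths together

Fix $n$ and $t$, and write $\kappa=n^{-3}$. Let $x_i=\log(K_{n,i}(t)/\kappa_{n,i})$ for $0\le i\le N$. Then $x_0=S_n(t)\le0$, and $x_i\le\log5<2$.

Integrate the second line of (6.1) in time. Use $K_k'=K_kY_k>0$, $K_k^0\le\kappa^2$ and the definition of $K_k^0$. The result is

$$x_{i+1}=\phi(x_i)+O(\kappa^2),\qquad \phi(x)=x+\gamma_3\kappa(1-e^x).$$

On $(-\infty,2]$ we have $0\le\phi'\le1$, and $\phi(0)=0$. Hence the exact iterates $\bar x_i=\phi^{\circ i}(x_0)$ are nonpositive and nondecreasing, with increments at most $\gamma_3\kappa$. Also $|x_i-\bar x_i|\le CN\kappa^2=Cn^{-2}$. It follows that

$$S_n-1\le x_i\le\min\big(Cn^{-2},\ S_n+Cn\big),\qquad x_i\le x_N+1.\tag{6.5}$$

With (5.1), this gives $m_k\le2\kappa_k$. **This improves (B3).**

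### 6.3. No sheet can be first

Define the total output of the $n$-th converter by

$$I_n(t)=\beta\int_0^tK_{n,N}X_{n,N}\,ds .$$

We have $\sum_i\int_0^tK_{n,i}Y_{n,i}\le\sum_iK_{n,i}(t)\le Cn$. Summing (6.1) and (6.2) therefore gives

$$\int_0^t(Y_{n+1,0}-Y_{n,0})\,ds=(1+O(n^{-2}))\,I_n(t)+O(n).\tag{6.6}$$

We claim that

$$I_n(t)\le Cn^{10}.\tag{6.7}$$

If $S_n(t)\le-n^4$, then (6.5) and the monotonicity of $K_{n,N}$ give $I_n\le\beta TU_ne^{Cn-n^4}\le1$. Otherwise, (B1) *for sheet $n+1$* bounds the left side of (6.6):

$$S_{n+1}-S_n+A_{n+1}-A_n\le Cn^{10}.$$

This proves (6.7).

Suppose now that $S_n$ reaches $-1$. It is strictly increasing, with $S_n'=Y_{n,0}$. Consider the time interval on which it rises from $-2$ to $-1$. There, (6.5) gives $K_{n,i}\ge e^{-3}\kappa_{n,i}$ for all $i$. Applying (6.1) to the $n^4$ amplifiers, we get

$$X_{n,N}\ge e^{cn}X_{n,0}\ge e^{cn}Y_{n,0}.$$

Integration over that interval gives $I_n\ge cn^{-2}e^{cn}$. For large $n_0$, this contradicts (6.7). Hence $S_n<-1$. **This improves (B1).**

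### 6.4. The maximal gain

Errors in the electromagnetic field are also amplified. The next estimate shows that they cannot gain much more than the sheets do. This is where we use that $y^*$ is a maximum point.

**Lemma 6.1.** *Let*

$$\Gamma_n(t)=\sup_{\mathbb H_n}(w_3)_+,\qquad g_n(t)=\exp\Big(-\frac{A_n}2+\frac12\int_0^t\Gamma_n\,ds\Big).$$

*Then $g_n\le e^{CL_n}$.*

*Proof.* Fix $y\in\mathbb R^3$, and consider an amplifier $k=(n,i)$.

- If $|y-P_n|\ge R_n^{1/2}\rho_k$, then $|v_k(y)|\le\varepsilon_n$ by (4.2).
- If $|y-P_n|\le R_n^{-1/2}\rho_k$, then $v_{k,3}(y)\le v_{k,3}(P_n)+\varepsilon_n\le C\varepsilon_n$, by (4.2) and (6.1).

At most one amplifier of the sheet satisfies neither condition. It contributes at most $C(K_kX_k+\varepsilon_n)$. By (6.5) and (6.1), $K_k\le Cn^{-1}K_{n,N}$ and $X_k\le2X_{n,N}$.

For the converter, use (5.2) and the maximality of $\beta$. Altogether,

$$\sup_y\sum_{i=0}^N(v_{n,i})_3\le\beta\Big(1+\frac Cn\Big)K_{n,N}X_{n,N}+CK_{n,N}Y_{n,N}+Cn^4\varepsilon_n .$$

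By (6.6) and (6.7), the time integral of the right side is at most

$$\int_0^t(Y_{n+1,0}-Y_{n,0})\,ds+Cn^9 .$$

Sum this over the sheets up to $n$. The remaining part of $w$ is bounded by $5$ on $\mathbb H_n$, by (3.3), (B5) and (4.5). Using (B1), we obtain

$$\int_0^t\Gamma_n\le5T+\int_0^tY_{n+1,0}+Cn^{10}\le A_n+Cn^{10}+C_* .\qquad∎$$

## 7. The field stays close to the sheets

In this section, $A\lesssim B$ means $A\le e^{CL_n}B$, where $C$ is independent of $D$. Define

$$\|F\|_{\rm tan}=\|F\|_2+\sup_\ell|\ell|^{-3/4}\|\Delta_\ell F\|_2 .$$

By Bernstein's inequality in $y'$, the Littlewood–Paley piece of $F$ at horizontal frequency $2^i$ has $\|\cdot\|_{2,6}$ norm at most $C2^{2i/3}\min(\|F\|_2,2^{-3i/4}\|F\|_{\rm tan})$. Summing over $i\ge0$ gives

$$\|F\|_{2,6}\le C\|F\|_2^{1/9}\|F\|_{\rm tan}^{8/9}.\tag{7.1}$$

By (B2), (4.2), (4.4) and (4.5), on $[0,t_1]\times\mathbb H_n$ we have

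$$|w|+[w]_{1/3}+[w-z^e]_{3/4}\lesssim1.\tag{7.2}$$

**Lemma 7.1.** *For large $D$,*

$$\|\Psi^n\|_2\lesssim h_n^{1/27}g_n,\qquad \|F^n\|_{\rm tan}+\|\Phi^n\|_{\rm tan}\lesssim g_n .$$

*Proof.* Write $h=h_n$. Extend $w(t,y',Z_n)$ to be constant in time before $0$ and after $t_1$. Mollify it in $(t,y')$ at scale $h^{1/3}$, and call the result $w^\flat(t,y')$. Since $\mu<3$, (7.2) gives

$$|w-w^\flat|\lesssim h^{1/27}\ \text{ for }|y_3-Z_n|\le h,\qquad |\nabla_{t,y'}^iw^\flat|\lesssim h^{-i/3}\ \text{ for }i\le2.$$

Put $a^\flat=a_n^0\exp(\frac12\int_0^tw_3^\flat\,ds)$. For large $D$, the exponents defining $a^\flat$ and $a_n$ differ by at most $1$. Hence

$$|a^\flat-a_n|\lesssim h^{1/27}g_n,\qquad |\nabla_{t,y'}^ia^\flat|\lesssim h^{-i/3}g_n\ \text{ for }i\le2.$$

By (2.1), the vector $(\partial_t+\mathcal D+\mathcal J(w^\flat))\iota(a^\flat)$ is orthogonal to $\ker\mathcal A$. So there is a unique $F_1(t,y')\perp\ker\mathcal A$ with

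$$\mathcal AF_1=-\big(\partial_t+\mathcal D+\mathcal J(w^\flat)\big)\iota(a^\flat).$$

It is supported in $\operatorname{supp}a_n^0$. It satisfies $|F_1|\lesssim h^{-1/3}g_n$ and $|\nabla_{t,y'}F_1|\lesssim h^{-2/3}g_n$.

Let $F^\flat=\chi_n\iota(a^\flat)+\xi_nF_1$. Since $\xi_n'=\chi_n$ and $\mathcal A\iota(a^\flat)=0$,

$$\mathcal LF^\flat=\chi_n\big(\mathcal J(w)-\mathcal J(w^\flat)\big)\iota(a^\flat)+\xi_n\big(\partial_t+\mathcal D+\mathcal J(w)\big)F_1.$$

Using $\|\chi_n\|_2=1$ and $\|\xi_n\|_2\le Ch$, we get

$$\|\mathcal LF^\flat\|_2+\|F^\flat-\Phi^n\|_2\lesssim h^{1/27}g_n,\qquad \|F^\flat(0)-F_0^n\|_2\lesssim h^{2/3}g_n(0).$$

All these fields are supported in $\mathbb H_n$. Lemma 2.1, applied to $F^n-F^\flat$, proves the first estimate.

For the second estimate, note that $\|F_0^n\|_{\rm tan}\lesssim g_n(0)$. Lemma 2.1 gives $\|F^n\|_2\lesssim g_n$. Writing $F^n=(E^n,B^n)$, we have

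$$\mathcal L\Delta_\ell F^n=-\big(\Delta_\ell w\times B^n(\cdot+\ell),\ 0\big).$$

The right side is supported in $\mathbb H_n$, because $\ell$ is horizontal. Split $w=(w-z^e)+z^e$. By (7.2), (4.4) and Hölder's inequality, the right side has $L^2$ norm at most

$$|\ell|^{3/4}\big(e^{CL_n}\|F^n\|_2+\|F^n\|_{2,6}\big).$$

Lemma 2.1 and (7.1) now give

$$\frac{\|F^n(t)\|_{\rm tan}}{g_n(t)}\le e^{CL_n}+C_*\int_0^t\frac{\|F^n(s)\|_{\rm tan}}{g_n(s)}\,ds .$$

Grönwall's lemma yields $\|F^n\|_{\rm tan}\lesssim g_n$.

Finally, $\Delta_\ell a_n$ is supported in a set of bounded area, and

$$|\Delta_\ell a_n|\lesssim g_n\Big(|\ell|+\int_0^t|\Delta_\ell w_3(s,y',Z_n)|\,ds\Big).$$

The same splitting of $w$ gives $\|\Phi^n\|_{\rm tan}\lesssim g_n$. ∎

Combining Lemma 7.1, Lemma 6.1 and (7.1), we find

$$\|\Psi^n\|_{2,6}\le e^{CL_n}h_n^{1/243}=e^{(C-D/243)L_n}<e^{-4L_n},$$

provided that $D$ is large. **This improves (B4)** and completes the proof of Proposition 4.1.

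## 8. Proof of the theorem

The stated properties of the data were verified in Section 3.

**The existence time is finite.** If $T^*>T$, then $T\in\mathcal I$. By (6.4),

$$S_{n_0}(T)\ge\delta T-A_{n_0}=0 .$$

This contradicts Proposition 4.1. Hence $T^*\le T$, and all the estimates above hold on $[0,T^*)$.

**Proof of (b).** We have $u=\bar u+z+v$, where $\bar u$ and $z$ are bounded. Estimate (4.3) gives the pointwise bound with $x_*=P_\infty$. The $L^p$ bounds follow from it and from the energy inequality.

**Proof of (a).** Suppose that $\int_0^{T^*}\|u\|_\infty\,dt<\infty$. Below, $C'$ may depend on the solution, but not on $n$ or on $t<T^*$.

By the definitions of $m_k$ and $g_n$,

$$m_k\le C'e^{Cn-A_n},\qquad g_n\le C'e^{-A_n/2}.$$

Lemma 2.2(a) and (B2) then show that $\sum_k\|v_k\|_\infty\le C'$, so $u$ is bounded. Lemma 7.1 shows that $\sum_n\|F^n\|_{\rm tan}\le C'$. By (7.1) and interpolation, $\|F\|_{2,4}\le C'$. The trace theorem gives $\|\phi\|_{\infty,4}\le C\|\phi\|_{H^1}$. Therefore

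$$\|\,|F|\,\phi\,\|_2\le C'\|\phi\|_{H^1}\qquad\text{for all }\phi\in H^1(\mathbb R^3).\tag{8.1}$$

For $m=1$, the boundedness of $u$ and (8.1) imply

$$\|u\cdot\nabla u\|_{H^{m-1}}+\|j\times B\|_{H^{m-1}}\le C'\|(u,F)\|_{H^m},\qquad \|j\|_{H^m}\le C'\big(\|F\|_{H^m}+\|u\|_{H^{m+1}}\big).\tag{8.2}$$

Since $\alpha\ge1$, the $H^m$ energy estimate and (8.2) give

$$\frac d{dt}\|(u,F)\|_{H^m}^2+\nu\|u\|_{H^{m+1}}^2\le C'\|(u,F)\|_{H^m}^2 .$$

So $(u,F)$ is bounded in $H^1$.

It follows that (8.2) also holds for $m=2$. Indeed, the products $|F||\nabla F|$ and $|F||\nabla^2u|$ are controlled by (8.1), and $\|u\otimes u\|_{H^2}\le C\|u\|_\infty\|u\|_{H^2}$. The remaining products satisfy

$$\||\nabla u||F|^2\|_2\le\|\nabla u\|_6\|F\|_6^2\le C'\|u\|_{H^2},\qquad \||\nabla u||\nabla F|\|_2\le C'\|u\|_{H^3}.$$

Thus $(u,F)$ is bounded in $H^2$ on $[0,T^*)$. This contradicts $T^*<\infty$, and the theorem is proved. ∎

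## References

1. S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions I*, Invent. Math. 145 (2001).
2. D. Arsénio, I. Gallagher, *Solutions of Navier–Stokes–Maxwell systems in large energy spaces*, arXiv:1811.01364.
3. D. Arsénio, Z. Hassainia, H. Houamed, *Axisymmetric incompressible viscous plasmas: global well-posedness and asymptotics*, arXiv:2309.12060.
4. D. Arsénio, H. Houamed, *Damped Strichartz estimates and the incompressible Euler–Maxwell system*, arXiv:2204.04277.
5. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495.
6. E. De Giorgi, *Un esempio di estremali discontinue per un problema variazionale di tipo ellittico*, Boll. Un. Mat. Ital. (4) 1 (1968).
7. P. Germain, S. Ibrahim, N. Masmoudi, *Well-posedness of the Navier–Stokes–Maxwell equations*, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).
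8. H. Houamed, *Charge-free well-posedness and charge-driven norm inflation for the Euler–Maxwell system*, arXiv:2609.24481.
9. H. Houamed, S. Ibrahim, B. Said-Houari, *Optimal time-decay of global solutions to the Navier–Stokes–Maxwell system*, arXiv:2609.15095.
10. K. Kang, J. Lee, D. D. Nguyen, *Well-posedness, magnetic helicity conservation, inviscid limit and asymptotic stability for the generalized Navier–Stokes–Maxwell equations*, arXiv:2401.14839.
11. Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.
12. J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
13. N. Masmoudi, *Global well posedness for the Maxwell–Navier–Stokes system in 2D*, J. Math. Pures Appl. 93 (2010).
14. OpenAI, *Finite time blowup for Navier–Stokes*, manuscript, September 2026.
15. C. Yu, *Spectral compactness and critical Lorentz defects for Maxwell–Ohm evolution with prescribed velocity*, arXiv:2609.24962.
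16. F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.
17. Ya. B. Zel'dovich, *Generation of waves by a rotating body*, JETP Lett. 14 (1971).
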